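\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,enumitem,geometry,hyperref}
\setenumerate{label={\normalfont(\roman*)},itemsep=3pt}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\renewcommand{\S}{\mathbb S}
\newcommand{\E}{\mathcal E}
\newcommand{\U}{\mathcal U}
\newcommand{\Hm}{\mathcal H}
\newcommand{\dd}{\mathbf d}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\area}{area}

\begin{document}

\title[Approximation and homotopy for maps of finite Faddeev--Skyrme energy]
{Approximation and homotopy\\ for maps of finite Faddeev--Skyrme energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

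\begin{abstract}
Maps of finite Faddeev--Skyrme energy from a compact $3$-manifold into a closed manifold can be everywhere discontinuous. We prove that continuous maps are nevertheless dense among them in the energy topology, and deduce that the connected components of the energy space are the homotopy classes, each of which contains a minimizer. We also construct smooth approximations whose $2\times2$ minors converge in the scale-invariant space $L^{3/2}$, and in $L^2$ if the map has only point and line singularities.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a compact connected Riemannian $3$-manifold, with or without boundary, and let $N\subset\R^m$ be a compact submanifold without boundary. The Faddeev--Skyrme energy of $u\colon M\to N$ is
\[
\E(u):=\int_M e(u)\,,\qquad e(u):=|du|^2+|J(u)|^2\,,\qquad J(u):=(du^i\wedge du^j)_{i<j}\,.
\]
The case $N=\S^3$ is Skyrme's model. The case $N=\S^2$, where $|J(u)|=|u^*\omega_{\S^2}|$, is Faddeev's. The natural domain of $\E$ is the complete metric space
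\[
\U(M;N):=\{u\in W^{1,2}(M;N)\colon \E(u)<\infty\}\,,\quad
\dd(u,v):=\|u-v\|_{W^{1,2}}+\|J(u)-J(v)\|_{L^2}\,.
\]

In both models solitons are sought as minimizers in a homotopy class, although finite-energy maps need not be continuous. The problem of approximating them by more regular maps goes back to Esteban \cite{Est}. It is raised again in \cite{AK3} and \cite[Open Problem~6]{Riv}; see also \cite{GHY}. Guerra, Lamy and Zemas \cite{GLZ2} used Hopf lifts to solve a weaker version for $N=\S^2$, in which a primitive of $u^*\omega_{\S^2}$ is required to converge in $L^2$. In this paper we deal with the convergence of $J(u)$ itself.

A simple example shows the difficulty. If $\gamma$ is a closed geodesic in $N$ and $f\in W^{1,2}(M)$ is unbounded on every open set, then $u=\gamma\circ f$ is nowhere continuous, and its energy is finite because $du$ has rank one. Mollification destroys this property, and controls the minors only in $L^1$. Homogeneous extension, the other standard tool \cite{Bet}, produces minors of size $|x|^{-2}$, which are not even in $L^{3/2}$. Our main result is that the discontinuities can always be removed at an arbitrarily small cost.

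\begin{theorem}\label{thm:density}
For every $u\in\U(M;N)$ there exist continuous maps $u_k\in\U(M;N)$ such that
\[
u_k\to u\ \text{ strongly in }W^{1,2}\,,\qquad J(u_k)\to J(u)\ \text{ strongly in }L^2\,.
\]
\end{theorem}

There is no condition on the topology of $M$ or $N$, in contrast with the situation in $W^{1,2}(M;N)$ \cite{SU,Bet,HL}.

In the absence of an approximation theorem, topological sectors have been defined by integral formulas and liftings. This was done for $\S^3$ in \cite{Est,EM} and for $\S^2$ in \cite{LY,AK2,AK3,GLZ1}. Related energies for Lie groups and homogeneous spaces are treated in \cite{AK1,Kos}. Auckly and Kapitanski \cite[\textsection5]{AK2} asked for the appropriate notion of homotopy for finite-energy maps, and \cite{AKS} asks whether the sectors are path connected. We obtain the following description for every target. It involves the full homotopy class, whereas weak convergence in $W^{1,2}$ preserves in general only the $1$-homotopy type \cite{Whi}.

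\begin{theorem}\label{thm:homotopy}
There is a unique locally constant map $u\mapsto[u]$ from $\U(M;N)$ to the set $[M,N]$ of homotopy classes which sends each continuous map to its class. Moreover:
\begin{enumerate}
\item if $u_k\rightharpoonup u$ in $W^{1,2}$ and $\sup_k\E(u_k)<\infty$, then $[u_k]=[u]$ for large $k$;
\item the sets $\U_\alpha:=\{u\colon [u]=\alpha\}$, $\alpha\in[M,N]$, are the connected components of $\U(M;N)$;
\item $\E$ attains its minimum on each $\U_\alpha$, and this minimum is the infimum of $\E$ over the continuous maps in $\alpha$. Only finitely many classes have minimal energy below a given bound.
\end{enumerate}
\end{theorem}

We next turn to smooth maps. The norm $\|J(u)\|_{L^{3/2}}$ is scale invariant, and it controls the integrals which define the degree and the Hopf invariant.

\begin{theorem}\label{thm:smooth}
Let $u\in\U(M;N)$.
\begin{enumerate}
\item There exist $u_k\in C^\infty(M;N)$ in the class $[u]$ such that $u_k\to u$ strongly in $W^{1,2}$ and $J(u_k)\to J(u)$ strongly in $L^{3/2}$.
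\item Suppose that $u$ is locally Lipschitz outside a compact set whose $r$-neighbourhoods have volume $O(r^2)$, such as a finite union of points and Lipschitz curves. Then one can also have $J(u_k)\to J(u)$ strongly in $L^2$.
\end{enumerate}
\end{theorem}

In (i) the $3\times3$ minors converge in $L^1$, since they are bounded by $|J(u_k)|^{3/2}$. For maps $\S^3\to\S^2$, the co-closed primitives of $u_k^*\omega_{\S^2}$ converge in $L^3$. Hence the degree and Hopf integrals of $u$ equal the corresponding invariants of $[u]$, which explains their integrality \cite{EM,AK3,GLZ1}. On $\R^3$ we find that passing from continuous to Sobolev maps does not lower the energy of the solitons.

\begin{corollary}\label{cor:R3}
If $u\colon\R^3\to N$ has finite energy, there are continuous maps $u_k\colon\R^3\to N$, each constant outside a compact set, such that $u_k\to u$ in $L^2_{\rm loc}$ and $(du_k,J(u_k))\to(du,J(u))$ in $L^2(\R^3)$. In particular, for $N=\S^3$ or $\S^2$, the infimum of the energy among maps with a given degree or Hopf integral equals its infimum among continuous maps which are constant near infinity and have that degree or Hopf invariant.
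\end{corollary}

We do not know whether the conclusion of Theorem~\ref{thm:smooth}(ii) holds for every $u$. Thus \cite[Open Problem~6]{Riv} is not completely solved here. Nor do we prove that the components $\U_\alpha$ are path connected.

The proof of Theorem~\ref{thm:density} rests on the following observation. On a generic fine grid, the part of the $2$-skeleton where $u$ oscillates is mapped to a set of small total area; the exponents in $\E$ are exactly critical for this estimate. A Lipschitz map of $\R^m$, close to the identity, collapses that set to one dimension. The oscillation can then be contracted along trees, which creates no minors.

The collapse extends to $\R^m$ a planar construction of Preiss and Matou\v sek \cite{Mat}, see also \cite{ACP}. That simply connected surfaces of small area are close to trees is an idea of Gromov \cite{Gro}, and the factorization of rank-one Lipschitz maps through trees is due to Wenger and Young \cite{WY}. Generic grids and good and bad cubes come from \cite{Whi,Bet,HL}, and Lemma~\ref{lem:open} is a variant of the opening technique of \cite{BL}.

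\section{Preliminaries}

If $\partial M\neq\emptyset$, we extend all maps by reflection to the double of $M$, and restrict the resulting approximations and homotopies. We may therefore assume that $\partial M=\emptyset$. Constants $C$ depend only on $M$ and $N\subset\R^m$. For a measurable map, $u(A)$ denotes the essential range of $u$ on $A$, which is a closed set.

\subsection{Some elementary facts about minors}

We also write $J(A)$ for the vector of $2\times2$ minors of a linear map $A$. Then $|J(A)|\le|A|^2$ and
\begin{equation}\label{eq:sum}
|J(A+B)|\le|J(A)|+C|A||B|+|B|^2\,.
\end{equation}
If $|A\xi|\le L|A'\xi|$ for all $\xi$, then $A=SA'$ with $\|S\|\le L$, and so $|J(A)|\le L^2|J(A')|$. In particular, for a Sobolev map $u$ and an $L$-Lipschitz map $\Phi$,
\begin{equation}\label{eq:comp}
|d(\Phi\circ u)|\le L|du|\,,\qquad |J(\Phi\circ u)|\le L^2|J(u)|\quad\text{a.e.}
\end{equation}
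If $u_k\rightharpoonup u$ in $W^{1,2}$, then $du_k^i\wedge du_k^j=d(u_k^i\,du_k^j)$ converges to $du^i\wedge du^j$ in the sense of distributions. Hence $\E$ is weakly lower semicontinuous, and for $f\in L^1$,
\begin{equation}\label{eq:weak}
|J(u_k)|\le f+f_k\,,\quad \|f_k\|_{L^1}\to0\qquad\Longrightarrow\qquad|J(u)|\le f\quad\text{a.e.}
\end{equation}

We fix a compact tubular neighbourhood $N'$ of $N$, with nearest point projection $\Pi\colon N'\to N$. Note that $|\Pi(y)-z|\le2|y-z|$ for $z\in N$. Let $q\in\{3/2,2\}$, and suppose that $N'$-valued maps satisfy $u_k\to u$ in $W^{1,2}$ and $J(u_k)\to J(u)$ in $L^q$. By the chain rule and dominated convergence, $\Pi\circ u_k\to\Pi\circ u$ in the same sense.

We measure discontinuities by
\[
\osc(u):=\sup_{x\in M}\lim_{s\to0}\diam u(B_s(x))=\lim_{s\to0}\sup_{x\in M}\diam u(B_s(x))\,,
\]
where the equality follows from compactness. A map has a continuous representative if and only if $\osc(u)=0$.

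\subsection{Generic grids}

Splitting each simplex of a smooth triangulation into four cubes, we identify $M$ with a finite complex $K$ of unit cubes. The identification is bi-Lipschitz and smooth on each cube. For dyadic $r\le1$, let $K_r$ be the subdivision of $K$ into cubes of side $r$, and let $K_r^j$ be its $j$-skeleton.

Embed $M$ in a Euclidean space. For small $a$, let $\tau_a(x)$ be the point of $M$ nearest to $x+a$. The maps $\tau_a$ are diffeomorphisms which tend smoothly to the identity as $a\to0$. If $a$ is uniformly distributed in the ball $B_r$, the law of $\tau_a(x)$ is supported in $B_{Cr}(x)$ and has density at most $Cr^{-3}$. Fubini's theorem gives, for Borel $f\ge0$ and small $r$,
\begin{equation}\label{eq:fubini}
\fint_{B_r}\Big(s^{3-j}\int_{K_s^j}f\circ\tau_a\,d\Hm^j\Big)\,da\le C\int_Mf\,,\qquad s\le r\,,\quad j=1,2,3\,.
\end{equation}
Given a bounded number of such estimates, Chebyshev's inequality provides a set of $a$ of positive measure for which they all hold without the average.

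Let $u\in W^{1,2}(M;\R^m)$, and take smooth maps $u_k$ with $\sum_k\|u_k-u\|_{W^{1,2}}^2<\infty$. If $u$ is continuous and $N$-valued, we take them $N$-valued and uniformly convergent. By \eqref{eq:fubini}, for a.e.\ $a$ we have $u_k\circ\tau_a\to u\circ\tau_a$ in $W^{1,2}$ on every edge, face and cube of every $K_s$. The restrictions of $u\circ\tau_a$ to these cells are then traces of one another, and their differentials are restrictions of $d(u\circ\tau_a)$. We only use such values of $a$.

\subsection{Surfaces of small area and trees}\label{sec:trees}

Let $X$ be a compact simply connected polyhedron of dimension at most $2$, with a piecewise smooth Riemannian metric $g$ and geodesic distance $d_g$. Fix a root $x_0\in X$ and set
\[
\rho:=d_g(x_0,\cdot)\,,\qquad h(x,y):=\sup_\gamma\min_\gamma\rho\,,\qquad d_T(x,y):=\rho(x)+\rho(y)-2h(x,y)\,,
\]
where $\gamma$ ranges over the paths from $x$ to $y$. We have $h(x,z)\ge\min\{h(x,y),h(y,z)\}$, and $d_T\le d_g$ is a pseudometric. The associated metric space $T$ is connected and $0$-hyperbolic, hence an $\R$-tree \cite[Chapter~2]{Chi}.

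The quotient map $\pi\colon X\to T$ is isometric on minimizing geodesics issuing from $x_0$. For $0\le s\le\rho(x)$, let $[x,s]$ be the point at distance $s$ from $\pi(x_0)$ on the segment leading to $\pi(x)$. Then $d_T([x,s],[y,t])=s+t-2\min\{s,t,h(x,y)\}$, and therefore
\begin{equation}\label{eq:treelip}
\begin{aligned}
d_T([x,s],[y,t])&\le|s-t|+d_T(x,y)\,,\\
d_T([x,s\rho(x)],[y,s\rho(y)])&\le s\,d_T(x,y)\qquad\text{for }0\le s\le1\,.
\end{aligned}
\end{equation}

If $f$ is a Lipschitz map from an open subset of $\R^n$ into $T$, and $\psi\colon T\to\R^m$ is Lipschitz, then
\begin{equation}\label{eq:rankone}
J(\psi\circ f)=0\quad\text{a.e.}
\end{equation}
Otherwise two components of $\psi\circ f$ would send a small circle to a planar loop winding once around some point. But the image of the circle under $f$ is a subtree, so this loop is contractible within its own image.

\begin{lemma}\label{lem:tree}
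Let $\eta>0$. Suppose either that $V=X$ and $\area_g(X)\le\eta^2$, or that $V$ is a component of $\{\rho>2\ell\}$, where $\ell\ge\eta$ and $\area_g\{\rho>\ell\}\le\eta^2$. Then
\[
d_T\le d_g\le d_T+3\eta\quad\text{on }V\times V\,.
\]
Moreover, for every $1$-Lipschitz map $\phi\colon(X,d_g)\to\R^m$ there is a $\sqrt m$-Lipschitz map $\psi_V\colon T\to\R^m$ with $|\psi_V\circ\pi-\phi|\le3\sqrt m\,\eta$ on $V$.
\end{lemma}

\begin{proof}
Let $x,y\in V$ and $h=h(x,y)$. If $h\le\eta$, then $d_g(x,y)\le\rho(x)+\rho(y)\le d_T(x,y)+2\eta$. Assume that $h>\eta$. In both cases of the statement we have $\area_g\{\rho>h-\eta\}\le\eta^2$. By the coarea formula there is $t\in(h-\eta,h)$ with $\Hm^1_g(\{\rho=t\})\le\eta$.

The points $x,y$ lie in one component $V'$ of $\{\rho>t\}$. The set $X\setminus V'$ is connected, because a minimizing geodesic from $x_0$ cannot leave $V'$ after entering it. Since $X$ is simply connected, it is unicoherent: two closed connected sets covering $X$ have connected intersection. Thus $\partial V'\subset\{\rho=t\}$ is connected, and its diameter is at most $\eta$. Following geodesics from $x$ and $y$ towards $x_0$ until they reach $\partial V'$, we obtain
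\[
d_g(x,y)\le\rho(x)+\rho(y)-2t+\eta\le d_T(x,y)+3\eta\,.
\]
For the last assertion take $\psi_V^i(z):=\inf_{y\in V}\big(\phi^i(y)+d_T(z,\pi(y))\big)$.
\end{proof}

\subsection{Collapsing a set of small area}

\begin{lemma}\label{lem:collapse}
Let $X$ be a finite disjoint union of squares, $\phi\in W^{1,2}(X;\R^m)$, and $E\subset X$ measurable. There is a $\sqrt m$-Lipschitz map $\Phi\colon\R^m\to\R^m$ such that
\[
J(\Phi\circ\phi)=0\ \text{ a.e.\ on }E\,,\qquad \sup_{y\in\R^m}|\Phi(y)-y|\le C\Big(\int_E|J(\phi)|\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
\emph{Step 1.} We first recall the planar construction of \cite{Mat,ACP}. Let $Y\subset\R^2$ be compact, with measure at most $A>0$. Cover it by $n$ closed squares of side $\sigma$, parallel to the axes, with $n\sigma^2\le2A$. Order their centres by $p\preceq p'$ if $|p'_2-p_2|\le p'_1-p_1$. Remove chains with at least $\sqrt n$ elements for as long as possible; this happens at most $\sqrt n$ times. By repeatedly removing the minimal elements, we split the remaining centres into at most $\sqrt n$ antichains.

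Each chain lies on a graph $y_2=f(y_1)$ and each antichain on a graph $y_1=f(y_2)$, with $f$ piecewise affine of slopes $\pm1$. Hence $Y\subset S_1\cup S_2$, where $S_2$ is a union of at most $\sqrt n$ stripes $\{f_l(y_1)\le y_2\le f_l(y_1)+2\sigma\}$, and $S_1$ has the same form with the coordinates exchanged. Rearrange the $f_l$ pointwise in increasing order, and then successively replace $f_l$ by $\max\{f_l,f_{l-1}+2\sigma\}$. This can only enlarge $S_2$, and makes the interiors of the stripes disjoint. The piecewise affine function
\[
G_2(y):=y_2-\sum_l\min\big\{(y_2-f_l(y_1))_+,2\sigma\big\}
\]
satisfies $|G_2-y_2|\le3\sqrt A$. Its differential is $\pm dy_1$ on $S_2$ and $dy_2$ elsewhere. We define $G_1$ symmetrically.

\emph{Step 2.} We construct $\phi_0=\phi$ and $\phi_{n+1}=\Phi_n\circ\phi_n$, where each component of $\Phi_n$ is piecewise affine with differential in $\{\pm dy_1,\dots,\pm dy_m\}$. Each $\Phi_n$ is then $1$-Lipschitz for the maximum norm, and a.e.\ every $d\phi_{n+1}^j$ is one of the $\pm d\phi_n^i$.

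Let $\nu_n(x)$ be the number of distinct lines spanned by the nonzero covectors $d\phi_n^j(x)$. It is nonincreasing in $n$, and $J(\phi_n)(x)=0$ if and only if $\nu_n(x)\le1$. Put
\[
\mu:=|J(\phi)|\,\Hm^2\,,\qquad E_n:=E\cap\{\nu_n\ge2\}\,,\qquad I_n:=\int_{E_n}\nu_n\,d\mu\,,
\]
so that $\mu(E_n)\le I_n\le m\mu(E_n)$. If $\mu(E_n)=0$, let $\Phi_n$ be the identity. Otherwise choose a compact set $Z\subset E_n$ with $\mu(Z)\ge\mu(E_n)/2$ on which $\phi_n$ is Lipschitz. By the area formula, each planar set $(\phi_n^i,\phi_n^j)(Z)$ has measure at most $\mu(E_n)$. For $i\ne j$, Step~1 therefore gives a function $G_{ij}$ of $(y_i,y_j)$ and a set $Z_{ij}$ such that
\[
|G_{ij}-y_j|\le3\sqrt{\mu(E_n)}\,,\qquad d(G_{ij}\circ\phi_n)=\pm d\phi_n^i\ \text{ a.e.\ on }Z_{ij}\,,\qquad Z_{ij}\cup Z_{ji}=Z\,.
\]

Consider the $m^m$ maps of $\R^m$ whose $j$-th component, for each $j$, is either $y_j$ or one of the $G_{ij}$. We claim that at a.e.\ $x\in Z$, composition with one of them strictly decreases $\nu_n(x)$. Let $\mathcal I$ and $\mathcal I'$ be the sets of indices corresponding to two different lines at $x$. If every $j\in\mathcal I'$ admits some $i\in\mathcal I$ with $x\in Z_{ij}$, then replacing each such $y_j$ by $G_{ij}$ eliminates the second line. If not, there is $j\in\mathcal I'$ with $x\in Z_{ji}$ for all $i\in\mathcal I$, and replacing each such $y_i$ by $G_{ji}$ eliminates the first line. This proves the claim.

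One of these maps, which we take as $\Phi_n$, thus decreases $\nu_n$ on a subset of $Z$ of $\mu$-measure at least $m^{-m}\mu(Z)$. Hence $I_{n+1}\le(1-c)I_n$ for some $c=c(m)>0$, and
\[
\sum_n\sup_y|\Phi_n(y)-y|\le C\sum_n\sqrt{\mu(E_n)}\le C\sqrt{\mu(E)}\,.
\]
The compositions $\Phi_n\circ\dots\circ\Phi_0$ converge uniformly to a map $\Phi$ which is $1$-Lipschitz for the maximum norm. Finally, $\phi_n\rightharpoonup\Phi\circ\phi$ in $W^{1,2}$ and $|J(\phi_n)|\le m|J(\phi)|(\mathbf 1_{X\setminus E}+\mathbf 1_{E_n})$. We conclude by \eqref{eq:weak}.
\end{proof}

\subsection{Homotopies on squares and extensions to cubes}

Let $F=[-1,1]^2$ and $Q=[-1,1]^3$. We write their points as $s\theta$, with $s\in[0,1]$ and $\theta$ on the boundary. For $X\in\{F,\partial Q\}$ and $\phi\in W^{1,2}(X;\R^m)$, set
\[
P\phi(x):=\int_X\frac{|d\phi(y)|}{|x-y|}\,dy\,,\qquad\text{so that}\quad\|P\phi\|_{L^2}\le C\|d\phi\|_{L^2}\,.
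\]
A Lipschitz function $f$ satisfies the usual potential estimates
\begin{equation}\label{eq:potential}
f\le\max_{\partial F}f+Pf\ \text{ on }F\,,\qquad |f(x)-f(y)|\le C\big(Pf(x)+Pf(y)\big)\ \text{ on }\partial Q\,.
\end{equation}

As in \cite{SU}, mollification and the two-dimensional Poincar\'e inequality give piecewise smooth maps $\phi_k\to\phi$ in $W^{1,2}(X)$ with $\sup_X\dist(\phi_k,\phi(X))\to0$. If $X=F$ and the trace of $\phi$ is in $W^{1,2}(\partial F)$, we can also have convergence in $W^{1,2}(\partial F)$. To see this, extend $\phi$ homogeneously outside $F$, mollify, restrict to a generic slightly larger square, and rescale.

We equip $X$ with the metrics
\[
g_k:=\phi_k^*g_{\R^m}+k^{-2}g_X\,,
\]
where $g_X$ is the flat metric, and use the notation of \textsection\ref{sec:trees} without the index $k$. The map $\phi_k$ is $1$-Lipschitz for $g_k$, and $|d\rho|\le|d\phi_k|+1/k$. The area densities of $g_k$ converge to $|J(\phi)|$ in $L^1$.

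\begin{lemma}\label{lem:face}
Let $\phi\in W^{1,2}(F;\R^m)$ have trace in $W^{1,2}(\partial F)$, with tangential derivative $\phi'$, and let $D^2:=\int_F|d\phi|^2+\int_{\partial F}|\phi'|^2$. Assume one of the following:
\begin{itemize}
\item[\rm(A)] $D\le\eps$, and $J(\phi)=0$ a.e.\ on $\{P\phi>\eps\}$;
\item[\rm(B)] $J(\phi)=0$ a.e.\ on $F$.
\end{itemize}
Then there is $H\in W^{1,2}(F\times(0,1);\R^m)$ with values in $\phi(F)$, equal to $\phi$ on $F\times\{0\}$ and on $\partial F\times(0,1)$, such that
\[
\int|dH|^2\le CD^2\,,\qquad |J(H)|(x,t)\le|J(\phi)|(x)\,.
\]
In case {\rm(A)}, the trace $\tilde\phi:=H(\cdot,1)$ satisfies $\diam\tilde\phi(F)\le C\eps$. In case {\rm(B)}, $\tilde\phi$ belongs to $W^{1,2}(F)$, agrees with $\phi$ on $\partial F$, and satisfies
\begin{equation}\label{eq:top}
\diam\tilde\phi(F)\le CD\,,\qquad J(\tilde\phi)=0\,,\qquad|d\tilde\phi|(s\theta)\le C\big(|\phi'(\theta)|+D\big)\,.
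\end{equation}
In case {\rm(B)}, moreover, $H$ is Lipschitz if $\phi$ is.
\end{lemma}

\begin{proof}
We may assume $D>0$. Place the root on $\partial F$. By \eqref{eq:potential} there is $C_0$ such that, for large $k$,
\[
\rho\le C_0D\ \text{ on }\partial F\,,\qquad \rho\le C_0D+P\phi_k\ \text{ on }F\,.
\]
In particular $\|\rho\|_{L^2}\le CD$. We construct Lipschitz maps $H_k$, and obtain $H$ as a subsequential weak limit.

\emph{Case} (A). Let $\ell:=(C_0+2)\eps$. The set $\{\rho>\ell\}$ misses $\partial F$ and is contained in $\{P\phi_k>2\eps\}$. Since $P\phi_k\to P\phi$ in $L^2$, the assumption gives $\area_{g_k}\{\rho>\ell\}\le\eta_k^2$ for some $\eta_k\downarrow0$.

Let $\chi$ be $0$ on $[0,2\ell]$, $1$ on $[3\ell,\infty)$, and affine in between. Put $\rho_t:=\rho-t(\rho-3\ell)_+$. Define $H_k(x,t):=\phi_k(x)$ where $\rho(x)\le2\ell$. On each component $V$ of $\{\rho>2\ell\}$ define
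\[
H_k(x,t):=\big(1-\chi(\rho(x))\big)\phi_k(x)+\chi(\rho(x))\,\psi_V\big([x,\rho_t(x)]\big)\,,
\]
where $\psi_V$ is given by Lemma~\ref{lem:tree} for $\phi_k$. By \eqref{eq:treelip} and $\eta_k\le\ell$, the map $H_k$ is Lipschitz and
\[
|dH_k|\le C\big(|d\phi_k|+1/k+\rho\big)\,.
\]

Where $\rho\le2\ell$ we have $|J(H_k)|=|J(\phi_k)|$. Where $\rho>3\ell$ we have $J(H_k)=0$, by \eqref{eq:rankone}. In the remaining region $H_k$ is independent of $t$ and locally $C$-Lipschitz for $g_k$, so the integral of $|J(H_k)|$ there is at most $C\eta_k^2$.

For $x\in V$ we have $[x,\rho_t(x)]=\pi(x')$, with $x'\in V$ on a geodesic from $x_0$ to $x$. Hence $H_k$ takes values within $C\eta_k$ of $\phi_k(F)$, and $|H_k(\cdot,1)-\phi_k(x_0)|\le3\ell+C\eta_k$. Also $|H_k(\cdot,0)-\phi_k|\le C\eta_k$. All assertions follow in the limit, using \eqref{eq:weak}.

\emph{Case} (B). Now $\area_{g_k}(F)\to0$, so Lemma~\ref{lem:tree} with $V=F$ gives $\psi$ with $\sup|\psi\circ\pi-\phi_k|\to0$. Let
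\[
f_0:=\pi\,,\qquad f_1(s\theta):=[\theta,s\rho(\theta)]\,.
\]
These maps agree on $\partial F$. By \eqref{eq:treelip}, the pointwise Lipschitz constant of $f_1$ at a.e.\ $s\theta$ is at most $C(|\phi_k'(\theta)|+D)$. Let $t\mapsto f_t(x)$ be the constant speed geodesic from $f_0(x)$ to $f_1(x)$, and set $H_k(x,t):=\psi(f_t(x))$. Then $J(H_k)=0$. The distance between two geodesics in a tree is convex, and therefore
\[
|dH_k|(s\theta,t)\le C\big(|d\phi_k|(s\theta)+\rho(s\theta)+|\phi_k'(\theta)|+D\big)\,.
\]
The map $H_k(\cdot,1)=\psi\circ f_1$ satisfies \eqref{eq:top} with $\phi_k'$ in place of $\phi'$, and we pass to the limit as before. If $\phi$ is Lipschitz, then the $\phi_k$, and hence the $H_k$, are uniformly Lipschitz.
\end{proof}

\begin{lemma}\label{lem:cube}
Let $\phi\in W^{1,2}(\partial Q;\R^m)$.
\begin{enumerate}
\item If $J(\phi)=0$, then $\phi$ has an extension $v\in W^{1,2}(Q;\R^m)$ with values in $\phi(\partial Q)$ such that
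\[
J(v)=0\,,\qquad |dv|(s\theta)\le C\big(|d\phi|+P\phi\big)(\theta)\,.
\]
\item If $\phi$ is piecewise affine, $\|d\phi\|_{L^2}<\alpha$ and $\|J(\phi)\|_{L^2}<\beta$, then $\phi$ has a Lipschitz extension $v$ with values in the convex hull of $\phi(\partial Q)$ such that
\[
\int_Q|dv|^2\le C\alpha^2\,,\qquad\int_Q|J(v)|^{3/2}\le C\alpha\beta\,.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Place the root at a minimum point of $P\phi_k$. Then $\rho\le C(P\phi_k+1/k)$ by \eqref{eq:potential}. Let $\psi$ be given by Lemma~\ref{lem:tree}, with $V=\partial Q$ and $\eta^2=\area_{g_k}(\partial Q)$. By \eqref{eq:treelip} and \eqref{eq:rankone}, the cone $v_k(s\theta):=\psi([\theta,s\rho(\theta)])$ satisfies
\[
J(v_k)=0\,,\qquad|dv_k|(s\theta)\le C\big(|d\phi_k|+P\phi_k+1/k\big)(\theta)\,.
\]
Its values lie within $C\eta$ of $\phi_k(\partial Q)$, and $|v_k-\phi_k|\le C\eta$ on $\partial Q$. In case (i) we have $\eta\to0$, and we take a weak limit.

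In case (ii) take $\phi_k=\phi$. Fix $k$ so large that $b:=|d\phi|+1/k$ and the area density $j$ of $g_k$ satisfy $\|b\|_{L^2}\le\alpha$ and $\|j\|_{L^2}\le\beta$. Note that $j\le b^2$ and $\eta^2\le C\min\{\alpha^2,\beta\}$. With $L:=1+\alpha\beta^{-1/2}$, define
\[
v(s\theta):=
\begin{cases}
\phi(\theta)+L^{-1}|\log s|\,\big(\psi(\pi(\theta))-\phi(\theta)\big)&\text{if }e^{-L}\le s\le1\,,\\
v_k(e^Ls\theta)&\text{if }s\le e^{-L}\,.
\end{cases}
\]
On the inner cube $J(v)=0$ and the Dirichlet energy is at most $C\alpha^2$. On the outer shell the maps $\theta\mapsto v(s\theta)$ are $C$-Lipschitz for $g_k$, and $|\partial_sv|\le C\eta/(Ls)$. Therefore
\[
|dv|\le Cs^{-1}(b+\eta)\,,\qquad|J(v)|\le Cs^{-2}(j+\eta b/L)\,.
\]
This gives the Dirichlet bound, as well as
\[
\int_Q|J(v)|^{3/2}\le CL\int_{\partial Q}j^{3/2}+CL^{-1/2}(\eta\alpha)^{3/2}\,.
\]
Both terms are at most $C\alpha\beta$. For the first, use $\int j^{3/2}\le\int bj\le\alpha\beta$ and $\int j^{3/2}\le C\beta^{3/2}$. For the second, use $L\ge\alpha\beta^{-1/2}$ and $\eta\le C\beta^{1/2}$. Finally, compose $v$ with the projection onto the convex hull of $\phi(\partial Q)$.
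\end{proof}

\subsection{Localization}

The preceding constructions increase the energy by a constant factor. The next two lemmas let us confine them to a set which carries little energy. The compact set $Z$ below is needed only for Corollary~\ref{cor:R3}, and may otherwise be taken empty.

\begin{lemma}\label{lem:open}
Let $u\in\U(M;N)$ be Lipschitz near a compact set $Z$, and let $\eps>0$. There is $u'\in\U(M;N)$, equal to $u$ near $Z$ and locally Lipschitz in an open set $G\supset Z$, such that
\[
\dd(u,u')<\eps\,,\qquad\|u-u'\|_{L^\infty}\le2\osc(u)+\eps\,,\qquad\int_{M\setminus G}\big(1+e(u')\big)<\eps\,.
\]
If $u$ is continuous, so is $u'$.
\end{lemma}

\begin{proof}
We work inside a cube of $K$. Let $0\notin Z$ be an $L^2$-Lebesgue point of $u$, $du$ and $J(u)$ at which $A:=du(0)$ maps into $T_{u(0)}N$. Almost every point outside $Z$ has these properties. The map $\xi(x):=u(x)-Ax$ satisfies $\fint_{B_s}e(\xi)\to0$ as $s\to0$.

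Fix $\kappa\in(0,1)$ and define on $B_s$
\[
\Psi(x):=\frac{(|x|-(1-\kappa)s)_+}{\kappa}\,\frac x{|x|}\,,\qquad w(x):=Ax+\xi(\Psi(x))\,.
\]
The map $\Psi$ is $\kappa^{-1}$-Lipschitz, and its Jacobian is at least $|\Psi|^2/s^2$. Changing variables and summing over dyadic annuli, we get
\[
\int_{B_s}\big(e(\xi\circ\Psi)+|\xi\circ\Psi-u(0)|^2\big)\le C\kappa^{-4}s^2\int_{B_s}\frac{e(\xi)+|\xi-u(0)|^2}{|y|^2}\,dy=o(s^3)\,.
\]
There is no jump across $\partial B_{(1-\kappa)s}$, because $0$ is a Lebesgue point of $u$. Thus $w$ is a Sobolev map, affine on $B_{(1-\kappa)s}$ and equal to $u$ on $\partial B_s$. Moreover $|w-u\circ\Psi|\le|A|s$, so $u':=\Pi\circ w$ is defined for small $s$. Since $d\Pi(u(0))A=A$, we obtain
\[
\int_{B_s}\big(|u'-u|^2+|du'-du|^2+|J(u')-J(u)|^2\big)=o(s^3)\,,\qquad|u'-u|\le2\diam u(B_s)+2|A|s\,.
\]

By Vitali's theorem, finitely many disjoint such balls, with closures in $M\setminus Z$ and arbitrarily small errors, cover $M\setminus Z$ up to a set of measure $\kappa$. Modify $u$ in each of them. Let $G$ be the union of the inner balls and a small neighbourhood of $Z$. Then $M\setminus G$ has measure at most $C\kappa$, and the lemma follows for small $\kappa$.
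\end{proof}

\begin{lemma}\label{lem:glue}
Let $u\in\U(M;N)$ be locally Lipschitz in an open set $G$ with $\int_{M\setminus G}(1+e(u))<\eps$, and let $Z\subset G$ be compact. There are a Lipschitz function $\zeta\colon M\to[0,1]$, equal to $0$ near $Z$ and to $1$ near $M\setminus G$, and a continuous function $W\ge0$, with the following property. Let $q\in\{3/2,2\}$. Suppose that maps $v_r\in W^{1,2}(M;\R^m)$ with $|v_r|\le C$ converge to $u$ locally uniformly in $G$, and that
\begin{equation}\label{eq:weighted}
\limsup_{r\to0}\int_MW\big(|dv_r|^2+|J(v_r)|^q\big)\le C\int_MW\big(1+e(u)\big)\,.
\end{equation}
Then $w_r:=u+\zeta(v_r-u)$ satisfies
\[
\limsup_{r\to0}\Big(\|w_r-u\|_{W^{1,2}}^2+\|J(w_r)-J(u)\|_{L^q}^q\Big)\le C\eps\,.
\]
\end{lemma}

\begin{proof}
If $G=M$, take $\zeta=W=0$. Otherwise let $\sigma:=\dist(\cdot,M\setminus G)$. Choose $t>0$ such that $\sigma>t$ on $Z$, the set $\{\sigma=t\}$ is null, and $\int_{\{\sigma\le t\}}(1+e(u))<\eps$. Put $\lambda:=1+\sup_{\{\sigma\ge t\}}|du|$. Then choose $t'>t$ such that $\sigma>t'$ on $Z$ and the set $S:=\{t\le\sigma\le t'\}$ satisfies $\lambda^4\int_S(1+e(u))<\eps$.

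Let $\zeta$ be $1$ on $\{\sigma\le t\}$ and $0$ on $\{\sigma\ge t'\}$. Let $W\ge\mathbf 1_{\{\sigma\le t\}}+\lambda^4\mathbf 1_S$ be continuous, with $\int_MW(1+e(u))<3\eps$. For small $r$ we have $|dw_r-\zeta\,dv_r|\le\lambda$ on $S$. By \eqref{eq:sum}, it follows that on all of $M$
\[
|w_r-u|^2+|dw_r-du|^2+|J(w_r)-J(u)|^q\le CW\big(1+e(u)+|dv_r|^2+|J(v_r)|^q\big)\,.\qedhere
\]
\end{proof}

\section{Proofs of the main theorems}

The main step towards Theorem~\ref{thm:density} is the following approximation with bounded energy.

\begin{proposition}\label{prop:bounded}
Let $u\in\U(M;N)$, let $\eps>0$, and let $W\ge0$ be continuous. For small dyadic $r$ there are maps $v_r\in W^{1,2}(M;\R^m)$ of finite energy which satisfy \eqref{eq:weighted} with $q=2$, and such that:
\begin{enumerate}
\item $v_r(x)$ lies within $o(1)$ of the convex hull of $u(B_{Cr}(x))$, uniformly in $x$ as $r\to0$;
\item $\osc(v_r)\le C\eps$ and $\dist(v_r,N)\le C\eps$.
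\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: the oscillating part of the skeleton has an image of small area.} Let $f_r:=|du|^2\mathbf 1_{\{|du|^2>1/r\}}$, so that $\int_Mf_r\to0$. Choose $a\in B_r$ for which \eqref{eq:fubini} holds without the average, with $s=r$, for the three functions $e(u)$, $We(u)$ and $f_r$. Let $\phi$ be the restriction of $u\circ\tau_a$ to $K_r^2$.

For each face $F$ of $K_r$, define $D_F$ and $P\phi$ as in Lemma~\ref{lem:face}, after rescaling $F$ to $[-1,1]^2$. Call a cube \emph{bad} if one of its faces has $D_F>\eps$, and \emph{good} otherwise. Let $E\subset K_r^2$ consist of all faces of bad cubes, together with the sets $\{P\phi>\eps\}$ in the other faces.

The numbers
\[
b_F:=\int_Ff_r\circ\tau_a+r\int_{\partial F}f_r\circ\tau_a
\]
satisfy $\sum_Fb_F=o(1/r)$. Since $|du|^2\le1/r+f_r$, we have $D_F^2\le C(r+b_F)$. For small $r$, a face with $D_F>\eps$ therefore has $b_F\ge\eps^2/C$. Similarly, $P\phi$ is bounded on $F$ by $C\sqrt r$ plus a function whose squared $L^2(F)$-norm is at most $Cr^2b_F$. Chebyshev's inequality gives
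\[
\Hm^2(E)\le C\eps^{-2}r^2\sum_Fb_F=o(r)\,.
\]
On the other hand $\int_{K_r^2}|J(\phi)|^2\le C\E(u)/r$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:smallarea}
\int_E|J(\phi)|\to0\qquad\text{as }r\to0\,.
\end{equation}

\emph{Step 2: the faces.} Let $\Phi$ be given by Lemma~\ref{lem:collapse}, and put $\hat u:=\Phi\circ u\circ\tau_a$. By \eqref{eq:smallarea} we have $\|\hat u-u\circ\tau_a\|_{L^\infty}\to0$. By \eqref{eq:comp}, composition with $\Phi$ increases the energy on every cell by at most a fixed factor.

Apply Lemma~\ref{lem:face} to $\hat u$ on every face. We use case (B) on the faces of bad cubes, and case (A), with $\sqrt m\,\eps$ in place of $\eps$, on the others. The homotopies are stationary on the edges. They thus fit together into a homotopy $H$ on $K_r^2$, from $\hat u$ to a map $\tilde\phi$.

\emph{Step 3: good cubes.} Rescale a good cube $Q$ to $[-1,1]^3$ and set
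\[
w(s\theta):=\begin{cases}\hat u(2s\theta)&\text{if }s\le1/2\,,\\ H(\theta,2s-1)&\text{if }s\ge1/2\,.\end{cases}
\]
This map has trace $\tilde\phi$ and takes values in $\hat u(Q)$. Let $c_Q$ be the value of $\hat u$ at a vertex of $Q$. Every face of $Q$ has $D_F\le\eps$, so $|\hat u-c_Q|\le C\eps$ on the edges. The proof of Lemma~\ref{lem:face} shows that on each face $\tilde\phi$ stays within $C\eps$ of the value at the root, which lies on an edge. Hence $\tilde\phi(\partial Q)$ is contained in a closed ball of radius $C\eps$ centred at $c_Q$. We define $v_r$ on $Q$ by composing $w$ with the projection onto this ball. This preserves the trace and does not increase the energy.

\emph{Step 4: bad cubes.} On the boundary of a bad cube $Q$ we have $J(\tilde\phi)=0$, and we define $v_r$ by Lemma~\ref{lem:cube}(i). This extension is continuous on the closed cube. Indeed, \eqref{eq:top} gives $\int_{B_s(x)\cap\partial Q}|d\tilde\phi|^2\le C_Qs$ for all $x$ and $s$, with a constant depending on $Q$. Hence $P\tilde\phi$ is bounded, and the pointwise estimate of Lemma~\ref{lem:cube}(i) yields $\int_{B_s(x)\cap Q}|dv_r|^2\le C_Q's^2$. Morrey's lemma then applies.

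\emph{Step 5: conclusion.} The traces match, so $v_r\in W^{1,2}(M;\R^m)$. Scaling back, we find for every cube $Q$ that
\[
\int_Qe(v_r)\le C\sum_{j=1}^3r^{3-j}\int_{Q\cap K_r^j}e(u)\circ\tau_a\,d\Hm^j\,.
\]
The choice of $a$ and the uniform continuity of $W$ give \eqref{eq:weighted}. On each cube $v_r$ takes values in the convex hull of $\hat u(Q)$, which proves (i).

On a good cube $v_r$ stays within $C\eps$ of $c_Q$, and on a bad cube it takes values in $\hat u(Q)$. This bounds $\dist(v_r,N)$. Finally, near any point $x$, the restriction of $v_r$ to each cube containing $x$ has range of diameter at most $C\eps$. These cubes are boundedly many, and they are connected through faces containing $x$, on which the traces agree. Thus $\osc(v_r)\le C\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:density}]
We claim that for all $u\in\U(M;N)$ and $\delta>0$ there is $v\in\U(M;N)$ with
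\begin{equation}\label{eq:onestep}
\dd(u,v)\le\delta\,,\qquad\osc(v)\le\delta\,,\qquad\|u-v\|_{L^\infty}\le C\osc(u)+\delta\,.
\end{equation}
Given a small $\eps>0$, let $u'$ and $G$ be as in Lemma~\ref{lem:open}. Let $\zeta$ and $W$ be given by Lemma~\ref{lem:glue} for $u'$, and let $v_r$ be given by Proposition~\ref{prop:bounded} for $u'$, $\eps$ and $W$. By Proposition~\ref{prop:bounded}(i), $v_r\to u'$ locally uniformly in $G$, and
\[
\limsup_{r\to0}\|v_r-u'\|_{L^\infty}\le\osc(u')\le5\osc(u)+2\eps\,.
\]
Consider $w_r=(1-\zeta)u'+\zeta v_r$, and note that $(1-\zeta)u'$ is Lipschitz. For small $r$ we have
\[
\dd(w_r,u)\le C\sqrt\eps\,,\qquad\osc(w_r)\le C\eps\,,\qquad\dist(w_r,N)\le C\eps\,.
\]
If $\eps$ is small enough, $v:=\Pi\circ w_r$ satisfies \eqref{eq:onestep}.

Now start from $u_0:=u$, and obtain $u_n$ from $u_{n-1}$ by applying \eqref{eq:onestep} with $2^{-n}\delta$. Then $\|u_{n+1}-u_n\|_{L^\infty}\le C2^{-n}\delta$ for $n\ge1$. The sequence thus converges both for $\dd$ and in $L^\infty$. Its limit $u_\infty$ satisfies $\dd(u,u_\infty)\le\delta$ and $\osc(u_\infty)=0$, so it is continuous.

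We record that if $u$ is Lipschitz near a compact set $Z$, the construction gives $u_\infty=u$ on $Z$.
\end{proof}

For Theorem~\ref{thm:homotopy} we need a stability property which does not depend on any modulus of continuity.

\begin{proposition}\label{prop:stable}
For every $\Lambda>0$ there is $\delta>0$ such that any two continuous maps $u,v\in\U(M;N)$ with $\E(u),\E(v)\le\Lambda$ and $\|u-v\|_{L^2}\le\delta$ are homotopic.
\end{proposition}

\begin{proof}
\emph{Step 1: all dyadic faces have images of small area.} Let $\eta>0$ be small, depending only on $N$. For dyadic $r$ put $r_i:=2^{-i}r$. By the Cauchy--Schwarz inequality and \eqref{eq:fubini},
\[
\fint_{B_r}\sum_{i\ge0}\ \sum_{F\text{ face of }K_{r_i}}\Big(\int_F|J(u\circ\tau_a)|+|J(v\circ\tau_a)|\Big)^2da\le C\Lambda\sum_{i\ge0}r_i\le C\Lambda r\,.
\]
Choose $a$ for which this holds without the average, together with \eqref{eq:fubini} on $K_r^1$ for $e(u)+e(v)$ and $|u-v|^2$. Replace $u,v$ by the homotopic maps $u\circ\tau_a$ and $v\circ\tau_a$, and set $w(x,t):=(1-t)u(x)+tv(x)$. On an edge $\sigma$ of $K_r$, the map $u-v$ is small in $L^2$ and bounded in $W^{1,2}$, and $|J(w)|\le|u-v|(|du|+|dv|)$ on $\sigma\times[0,1]$. Fixing first $r=r(\Lambda,\eta)$ and then $\delta=\delta(\Lambda,\eta)$, we obtain
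\begin{equation}\label{eq:faces}
|u-v|<\eta\ \text{ on }K_r^1\,,\qquad\int_F|J(w|_F)|<\eta^2\,,
\end{equation}
whenever $F$ is a face of some $K_{r_i}\times\{0,1\}$, or $F=\sigma\times[0,1]$ for an edge $\sigma$ of $K_r$.

Fix $n$ such that $u$ and $v$ oscillate by less than $\eta$ on every cube of $K_{r_n}$. We now replace $u$ and $v$ by homotopic smooth approximations, which retain this property and \eqref{eq:faces} for $i\le n$.

\emph{Step 2: contractible carriers.} Consider the polyhedron
\[
X:=\big(K_{r_n}^2\times\{0,1\}\big)\cup\big(K_r^1\times[0,1]\big)\,,\qquad g:=w^*g_{\R^m}+\kappa g_X\,.
\]
For small $\kappa>0$, each of the finitely many faces above has $g$-area less than $\eta^2$. For a connected subcomplex $Y\subset X$, let $R(Y)$ be its Rips complex at scale $C_1\eta$. Its simplices are the finite subsets of $Y$ of diameter at most $C_1\eta$ in the intrinsic distance of $(Y,g)$. Clearly $Y\subset Y'$ implies $R(Y)\subset R(Y')$.

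Suppose that $Y$ is simply connected and $\area_g(Y)\le36\eta^2$. By Lemma~\ref{lem:tree} its distance differs from a tree pseudometric by at most $18\eta$, so $Y$ is Gromov hyperbolic with constant $C\eta$. Rips' theorem \cite[Proposition~III.$\Gamma$.3.23]{BH} states that the Rips complex of a geodesic hyperbolic space is contractible at every scale larger than a fixed multiple of the hyperbolicity constant. Hence $R(Y)$ is contractible, for a suitable absolute constant $C_1$.

Extend $w$ affinely over each simplex to a map $\bar w\colon R(X)\to\R^m$. It takes values within $(C_1+1)\eta$ of $N$, and hence in $N'$.

\emph{Step 3: the homotopy.} We use the carrier lemma, which follows by induction over skeleta. If a contractible complex is assigned monotonically to each cell of a finite polyhedral complex, then there is a continuous map sending each cell into its complex, and any two such maps are homotopic.

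The $2$-skeleton $\sigma^{(2)}$ of a cell $\sigma$ of $K_r\times[0,1]$ is simply connected and has at most $24$ faces. There is thus a map $f\colon M\times[0,1]\to R(X)$ with $f(\sigma)\subset R(\sigma^{(2)})$ for all $\sigma$. It remains to show that the two ends of the homotopy $\Pi\circ\bar w\circ f$ are homotopic to $u$ and $v$.

By symmetry we consider $t=0$, and identify $M$ with $M\times\{0\}$. For $0\le i\le n$ choose $f_i\colon M\to R(X)$ with
\[
f_i(\sigma)\subset R(\sigma\cap K_{r_i}^2)\qquad\text{for every cell }\sigma\text{ of }K_{r_i}\,,
\]
taking $f_0=f(\cdot,0)$. Both $f_i$ and $f_{i+1}$ send each cell $\sigma$ of $K_{r_i}$ into $R(\sigma\cap K^2_{r_{i+1}})$. This complex is contractible, since $\sigma\cap K^2_{r_{i+1}}$ is simply connected and has at most $36$ faces. Hence $f_0$ is homotopic to $f_n$. Finally, on each cube $\sigma$ of $K_{r_n}$ the map $\bar w\circ f_n$ takes values in the convex hull of $u(\sigma)$. Thus $|\bar w\circ f_n-u|<\eta$, and $\Pi\circ\bar w\circ f_n$ is homotopic to $u$.
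\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:homotopy}]
Given $u$, take continuous maps $u_k\to u$ as in Theorem~\ref{thm:density}. By Proposition~\ref{prop:stable}, their homotopy class is eventually constant and does not depend on the sequence. We call it $[u]$. By density, there is no other locally constant extension.

By approximation, $[u]=[v]$ whenever $\E(u),\E(v)<\Lambda$ and $\|u-v\|_{L^2}<\delta(\Lambda)$. In particular $[\,\cdot\,]$ is locally constant. Together with Rellich's theorem, this gives (i) and the finiteness statement in (iii). The minimum on $\U_\alpha$ is attained by (i) and lower semicontinuity. Its value is the stated infimum by Theorem~\ref{thm:density}.

Each $\U_\alpha$ is nonempty, open and closed. A continuous map $u\in\U_\alpha$ is joined to any uniformly close $f\in C^\infty(M;N)$ by the path $t\mapsto\Pi((1-t)u+tf)$. This path is $\dd$-continuous, because $J((1-t)u+tf)$ is a polynomial in $t$ with coefficients in $L^2$. Smooth maps in $\alpha$ are joined by smooth homotopies. Thus $\U_\alpha$ has a dense path connected subset, and (ii) follows.
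\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
In both parts it suffices to find Lipschitz approximations with values close to $N$, since these can be mollified and composed with $\Pi$.

(i) By Theorems~\ref{thm:density} and~\ref{thm:homotopy} we may assume that $u$ is continuous. Our approximations will then converge uniformly, and so lie in $[u]$. By Lemmas~\ref{lem:open} and~\ref{lem:glue}, it is enough to construct, for continuous $u$ and $W$, Lipschitz maps $v_r\to u$ uniformly which satisfy \eqref{eq:weighted} with $q=3/2$.

Choose $a\in B_r$ for which \eqref{eq:fubini} holds without the average, with $s=r$, for $e(u)$ and $We(u)$. Let $\phi$ be the restriction of $u\circ\tau_a$ to $K_r^2$. There are Lipschitz maps $\phi_k$ on $K_r^2$ which converge to $\phi$ uniformly, and in $W^{1,2}$ on each face. Since $J(\phi_k)\to J(\phi)$ in $L^1$, the sets
\[
E_k:=\{|J(\phi_k)|>|J(\phi)|+1\}\qquad\text{satisfy}\qquad\int_{E_k}|J(\phi_k)|\to0\,.
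\]
Let $\Phi_k$ be given by Lemma~\ref{lem:collapse} for $\phi_k$ and $E_k$. The maps $\Phi_k\circ\phi_k$ are Lipschitz, converge uniformly to $\phi$, and satisfy
\[
e(\Phi_k\circ\phi_k)\le C\big(1+|d\phi_k|^2+|J(\phi)|^2\big)\,.
\]
Fix a large $k$ and interpolate $\Phi_k\circ\phi_k$ on a fine regular triangulation. The differentials of the interpolants are bounded and converge a.e. We thus get a piecewise affine map $\bar\phi$ on $K_r^2$ with
\[
|\bar\phi-\phi|\le r\,,\qquad\int_Fe(\bar\phi)\le C\int_F\big(1+e(\phi)\big)\quad\text{for every face }F\,.
\]
Extend $\bar\phi$ to each cube $Q$ by Lemma~\ref{lem:cube}(ii). After scaling, the resulting Lipschitz map $v_r$ satisfies
\[
\int_Q\big(|dv_r|^2+|J(v_r)|^{3/2}\big)\le Cr\int_{\partial Q}\big(1+e(\phi)\big)\,,
\]
which implies \eqref{eq:weighted}. The convex hull property gives $v_r\to u$ uniformly.

(ii) Let $\Sigma$ be the compact set in the statement, and let $\Sigma_t$ be its $t$-neighbourhood. By Lemma~\ref{lem:glue} with $G=M\setminus\Sigma$, it suffices to modify the proof of Proposition~\ref{prop:bounded} so that $v_r$ is Lipschitz and $\dist(v_r,N)\to0$ uniformly.

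For a.e.\ $a$ the set $\tau_a(K_r^1)$ misses $\Sigma$. Indeed, if it meets $\Sigma$, then $\int_{K_r^1}\mathbf 1_{\Sigma_t}\circ\tau_a\ge t/C$ for all small $t$, while by \eqref{eq:fubini} the average of this integral is $O(t^2)$. We choose such an $a$, now taking $f_r:=e(u)\mathbf 1_{\Sigma_{Cr}}$.

Call a cube $Q$ bad if $\tau_a(Q)$ meets $\Sigma$, and let $E$ be the union of the faces of the bad cubes. There are $O(1/r)$ bad cubes, so $\Hm^2(E)=O(r)$. Also $\int_E|J(\phi)|^2=o(1/r)$. Hence \eqref{eq:smallarea} holds again. We repeat Steps~2--5, using the constant homotopy on the faces outside $E$ and omitting the projection in Step~3.

On good cubes $\hat u$ and $H$ are Lipschitz. On the faces of bad cubes $\tilde\phi$ is Lipschitz by \eqref{eq:top}, because $\hat u$ is Lipschitz on all edges. Its extension from Lemma~\ref{lem:cube}(i) is then Lipschitz too. Thus $v_r$ is Lipschitz, and it takes values in $\hat u(Q)$ on every cube $Q$, as required.
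\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:R3}]
Let $Q_R:=[-R,R]^3$, and choose radii $R\to\infty$ with $R\int_{\partial Q_R}|du|^2\to0$. Lemma~\ref{lem:collapse} gives $\Phi$ such that the restriction of $\Phi\circ u$ to $\partial Q_R$ has vanishing minors, and such that $\eta:=\sup_y|\Phi(y)-y|$ satisfies $R\eta^2\to0$.

Take $\zeta\colon Q_R\to[0,1]$ equal to $0$ on $Q_{R/2}$ and to $1$ on $\partial Q_R$, with $|d\zeta|\le C/R$. On $Q_R$ set $w:=u+\zeta(\Phi\circ u-u)$. Then $dw=A+B$, with $|A\xi|\le\sqrt m\,|du(\xi)|$ and $|B|\le C\eta/R$. Hence $e(w)\le C(e(u)+\eta^2R^{-2})$ by \eqref{eq:sum}.

Let $v$ be the extension of $\Phi\circ u|_{\partial Q_R}$ to $Q_R$ given by Lemma~\ref{lem:cube}(i). Set $w(s\theta):=v((2R-s)\theta)$ for $R\le s\le2R$ and $\theta\in\partial Q_1$. The pointwise bound on $dv$ shows that the energy of this shell is at most $CR\int_{\partial Q_R}|du|^2$, and that the trace on $\partial Q_{2R}$ is constant. Extend $w$ by this constant.

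The map $\Pi\circ w$ equals $u$ on $Q_{R/2}$, and its energy outside $Q_{R/2}$ tends to zero. We view it as a map on the torus obtained from $Q_{4R}$, and apply the proof of Theorem~\ref{thm:density} with $Z$ the closure of $Q_{4R}\setminus Q_{3R}$. This yields the maps $u_k$.

The degree and Hopf integrals pass to the limit, since $J(u_k)\to J(u)$ in $L^1\cap L^2\subset L^{3/2}$; for the Hopf integral we use the Hardy--Littlewood--Sobolev inequality. For each $u_k$ they equal the corresponding topological invariants, by the proof of Theorem~\ref{thm:smooth}(i) with a slightly smaller set $Z$. They are therefore eventually constant, and the two infima coincide.
\end{proof}

\end{document}
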